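# Fourier collocation without dealiasing: convergence for scalar conservation laws, divergence for the Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Fourier pseudospectral method for first-order equations, with no dealiasing, filtering or viscosity. For $u_t+(a(x)u)_x=0$ on $M$ grid points, we prove the sharp $O(M)$ stability bound for every Lipschitz coefficient, however often it changes sign. We then prove spectral convergence for every one-dimensional scalar conservation law, as long as the solution stays smooth. In contrast, the method diverges on a dense set of smooth data, inside an open set, for the two-dimensional incompressible Euler equations, even in the energy-conserving rotational form. It also diverges for a two-dimensional scalar law and for a one-dimensional $2\times2$ system.

## 1. Introduction

Let $x_j=2\pi j/M$, $0\le j<M$. Let $I$ be trigonometric interpolation and $D$ the Fourier differentiation matrix. Thus $D_{jj}=0$ and, for $j\ne k$,
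$$
D_{jk}=\frac{(-1)^{j-k}}{2\sin\frac{x_j-x_k}2}\quad(M\text{ odd}),\qquad
D_{jk}=\frac{(-1)^{j-k}}2\cot\frac{x_j-x_k}2\quad(M\text{ even}).
$$
Products of grid functions are pointwise. Put $\langle v,w\rangle=M^{-1}\sum_j v_jw_j$ and $\|v\|^2=\langle v,v\rangle$. Then $D^T=-D$, $\|D\|\le M/2$ and $\|v\|_\infty\le M^{1/2}\|v\|$.

The plain collocation method for $u_t+f(u)_x=0$ is $\dot v+Df(v)=0$. We ask whether this method, and its analogues for systems and for incompressible flow, converge to smooth solutions. The usual energy argument fails, because aliasing makes the commutator $[D,a]$ of size $M$ even for analytic $a$.

### Previous results

For $\dot v+D(av)=0$, Kreiss and Oliger [9] proved stability when $a$ has a strict sign. Gottlieb, Orszag and Turkel [7] treated a special class of sign-changing coefficients. Goodman, Hou and Tadmor [6] analyzed prototype coefficients such as $\sin x$. They proved that the $L^2$ amplification is $O(M)$ and that this order is attained.

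For nonlinear problems, Bardos and Tadmor [1] proved convergence to smooth solutions of the Burgers and Euler equations for the Galerkin and the 2/3-dealiased methods. Duchêne and Marstrander [5] treated quasilinear systems with dealiasing and low-pass filters. Ranocha [12] proved convergence of entropy-conservative schemes with local stencils. His Section 7 explains why the proof fails for Fourier collocation and leaves that case undecided.

Aliasing instability has been observed since Phillips [11]. To my knowledge, however, there was no polynomial stability bound for general sign-changing $a$, no convergence theorem up to the shock time for the aliased Burgers scheme with general smooth data, and no proof of divergence for a fixed smooth Euler flow.

### New results

**Theorem 1 (linear stability).** Let $a(x,t)$ be real, $2\pi$-periodic and Lipschitz in $x$, and $C^1$ in $t\in[0,T]$. Let $b(t)$ be a real grid function, continuous in $t$. Suppose that for constants $\Lambda>0$ and $K\ge0$,
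$$
|a|\le\Lambda,\qquad 2\pi\operatorname{Lip}_xa\le\Lambda,\qquad |a_t|\le K|a|,\qquad |b|\le K .
$$
Put $\gamma=(\Lambda+3K)/2$. Every solution of $\dot v+D(av)+bv=g$, and every solution of $\dot v+aDv+bv=g$, satisfies
$$
\|v(t)\|\le Me^{\gamma t}\Big(\|v(0)\|+\int_0^t\|g(s)\|\,ds\Big).
$$
For the first equation with $g=0$, we also have $\|av(t)\|\le\Lambda e^{\gamma t}\|v(0)\|$, uniformly in $M$.

The theorem covers every time-independent Lipschitz coefficient. By the lower bound of [6], the order $M$ cannot be improved.

**Theorem 2 (convergence up to the shock).** Let $f\in C^\infty(\mathbb R)$ and $s>9/2$. Let $u\in C([0,T];H^s(\mathbb T))$ solve $u_t+f(u)_x=0$. For large $M$, each of the schemes
$$
\dot v+Df(v)=0,\qquad\qquad \dot v+f'(v)Dv=0,
$$
with $v_j(0)=u(x_j,0)$, has a solution on $[0,T]$, and
$$
\sup_{t\le T}\|Iv(t)-u(t)\|_{L^2}\le CM^{2-s}.
$$

**Theorem 3 (fully discrete convergence).** Suppose in addition that $u$ is $C^\infty$. Fix any $\theta>0$ and any integer $m\ge0$. For large $M$ and $0<\tau\le M^{-\theta}$, the midpoint scheme
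$$
v^{n+1}=v^n-\tau Df\Big(\frac{v^n+v^{n+1}}2\Big),\qquad v^0_j=u(x_j,0),
$$
has a solution with $\max_{n\tau\le T}\|Iv^n-u(n\tau)\|_{H^m}\le C(\tau^2+M^{-m})$.

For the negative results, take $M=2N+1$ points in each direction. Write $\nabla_N=(D_1,D_2)$, and let $P$ be the Leray projection. We consider three problems.

**(E)** The incompressible Euler equations on $\mathbb T^2$, discretized by $\dot v+PQ(v)=0$. Here $Q$ is the convective, divergence or rotational form:
$$
Q(v)=(v\cdot\nabla_N)v,\qquad \nabla_N\cdot(v\otimes v),\qquad (D_1v_2-D_2v_1)\,(-v_2,v_1).
$$
The rotational form conserves energy exactly.

**(S)** The scalar law $u_t+(u^2/2+Ru)_x-Ru_y=0$, with $R$ a sufficiently large constant, discretized by replacing $\partial_x,\partial_y$ with $D_1,D_2$.

**(Z)** The equation $z_t+(\bar z^2/2)_x=0$ for $z=z_1+iz_2$. This is a real symmetric $2\times2$ system with speeds $\pm|z|$. For a real $\alpha\ne\frac12$, it is discretized by
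$$
\dot z+\alpha D(\bar z^2/2)+(1-\alpha)\bar zD\bar z=0.
$$
The plain method is $\alpha=1$. The choice $\alpha=2/3$ is entropy-conservative flux differencing, with two-point flux $(\bar z_j^2+\bar z_j\bar z_k+\bar z_k^2)/6$.

Each scheme starts from $\pi_Nu_0$, where $\pi_N=PI$ in (E) and $\pi_N=I$ otherwise. We identify its solution $v_N$ with its interpolant.

**Theorem 4 (divergence).** For each of these schemes there are $\delta_*>0$, a nonempty open set $\mathcal O$ of $C^\infty$ data (divergence free in (E)), and a dense $G_\delta$ subset $\mathcal G\subset\mathcal O$ with the following property. If $u$ is the smooth solution with datum $u_0\in\mathcal G$, there are $N_j\to\infty$ and $t_j\to0^+$ such that
$$
\liminf_{j\to\infty}\|v_{N_j}(t_j)-u(t_j)\|_{L^2}\ge\delta_* .
$$
In particular, there is no $T>0$ for which $v_N\to u$ in $C([0,T];L^2)$.

So Theorem 2 extends neither to all systems nor to two dimensions. Case (Z) with $\alpha=2/3$ shows that the convergence theorem of [12] does not extend to Fourier collocation.

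### Method

The strategy resembles that of Cheng, Feng, Gottlieb and Wang [3], who treat the "good" Boussinesq equation. They keep the aliasing error and control it by an inequality from [8]. They then estimate a modified energy of the error under an a priori bound, and recover that bound from high-order consistency.

Their inequality bounds the interpolant of a product in $H^k$. For a first-order equation this loses a derivative. We replace it by a *one-sided* inequality: against a Pick function, the aliasing error has a sign. This is a trigonometric form of Loewner's positivity theorem [10]. A standard bootstrap then gives Theorem 2, and their high-order consistency argument leads to Theorem 3. Theorem 4 uses an $\ell^1$ aliasing bound and a similar bootstrap, together with an unstable aliased mode.

Constants $C,c>0$ are independent of the grid and the time step. We use the standard interpolation estimates [2]: for $s>3/2$ and $0\le m\le s$,
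$$
\|Ig-g\|_{H^m}\le CM^{m-s}\|g\|_{H^s},\qquad \|Dg-g'\|\le CM^{1-s}\|g\|_{H^s}. \tag{1}
$$
The first also holds on $\mathbb T^2$.

## 2. One-sided aliasing control

In the continuum, $2\int Gyy'+\int G'y^2=0$ for smooth periodic $G$ and $y$. On the grid, half of this identity survives for the following singular weights.

**Lemma 5.** Let $G(x)=c_0-\sum_{i=1}^nc_i\cot\frac{x-p_i}2$, where $c_0\in\mathbb R$, $c_1,\dots,c_n\ge0$, and the real numbers $p_i$ are not nodes. Then every real grid function $y$ satisfies
$$
2\langle Gy,Dy\rangle+\langle G'y,y\rangle\ge0 .
$$

*Proof.* By skew-symmetry, the left side equals $M^{-1}\sum_{j,k}\mathcal L_{jk}y_jy_k$, where
$$
\mathcal L_{jk}=(G_j-G_k)D_{jk}\quad(j\ne k),\qquad \mathcal L_{jj}=G'(x_j).
$$
By linearity it suffices to take $G=-\cot\frac{x-p}2$. With $s_j=\sin\frac{x_j-p}2$,
$$
G_j-G_k=\frac{\sin\frac{x_j-x_k}2}{s_js_k},\qquad G'(x_j)=\frac1{2s_j^2}=\frac{1+G_j^2}2 .
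$$
Hence, for all $j,k$ including $j=k$,
$$
\mathcal L_{jk}=\frac{(-1)^{j+k}}{2s_js_k}\quad(M\text{ odd}),\qquad
\mathcal L_{jk}=\frac{(-1)^{j+k}}2(1+G_jG_k)\quad(M\text{ even}).
$$
Both matrices are positive semidefinite. ∎

These weights can match any sign pattern, with bounds independent of the number of sign changes.

**Lemma 6.** Let $a$ be real and periodic, with $|a|\le\Lambda$ and $2\pi\operatorname{Lip}a\le\Lambda$. There is a function $G$ as in Lemma 5, depending only on the set $\{j:a(x_j)\ge0\}$, such that at every node
$$
\Lambda^{-1}a^2\le Ga\le\Lambda,\qquad G'a^2\le\Lambda\,Ga . \tag{2}
$$

*Proof.* If that set contains all nodes or none, take $G=1$ or $G=-1$ respectively.

Otherwise, mark the midpoint of each pair of neighbouring nodes of which exactly one has $a\ge0$. Label these points
$$
q_1<p_1<\dots<q_n<p_n<q_{n+1}=q_1+2\pi,
$$
so that $\Omega=\bigcup_i(q_i,p_i)\subset\mathbb T$ contains exactly the nodes with $a\ge0$. Define
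$$
G(x)=-\prod_{i=1}^n\frac{\sin\frac{x-q_i}2}{\sin\frac{x-p_i}2}.
$$
The $i$-th factor is $2\pi$-periodic and is negative exactly on $(q_i,p_i)$. So $G>0$ on $\Omega$ and $G<0$ off $\overline\Omega$.

Let $x$ be at distance $d\in(0,\pi]$ from the marked points, and put $\sigma=\sin(d/2)$. Let $\Omega_x$ be whichever of $\Omega$ and $\mathbb T\setminus\Omega$ does not contain $x$. Pair each $p_i$ with $q_i$ if $x\notin\Omega$, and with $q_{i+1}$ if $x\in\Omega$. This gives
$$
\log|G(x)|=-\frac{\operatorname{sgn}G(x)}2\int_{\Omega_x}\cot\frac{x-t}2\,dt,
\qquad
\frac{G'(x)}{|G(x)|}=\int_{\Omega_x}\frac{dt}{4\sin^2\frac{x-t}2}.
$$
Every point of $\Omega_x$ is at distance at least $d$ from $x$. In the first formula, the positive and negative contributions are therefore each at most $\frac12\int_d^\pi\cot(t/2)\,dt=-\log\sigma$. The second integral is positive and at most $\cot(d/2)$. Thus
$$
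\sigma\le|G|\le\sigma^{-1},\qquad 0<G'\le\sigma^{-1}|G| . \tag{3}
$$

The function $G$ is real, and is a rational function of $e^{ix}$ that is finite at $0$ and $\infty$, with simple poles at $e^{ip_i}$. Partial fractions give the form in Lemma 5 with real coefficients. Since $G'>0$ near $p_i$, we have $c_i>0$.

Finally, let $x$ be a node. Then $d\ge\pi/M$, and $a$ has a zero within $\pi/M$ of every marked point. Hence
$$
|a(x)|\le2d\operatorname{Lip}a\le\Lambda d/\pi\le\Lambda\sigma .
$$
Since $Ga=|G||a|$ at the nodes, (3) gives (2). ∎

### Proof of Theorem 1

Consider the first equation with $g=0$. Because $|a_t|\le K|a|$, the sign of $a(x_j,t)$ does not depend on $t$. So a single $G$ satisfies (2) for all $t$.

Let $E=\langle Gav,v\rangle$. Lemma 5 with $y=av$, followed by (2), gives
$$
\dot E\le3KE-2\langle Gav,D(av)\rangle\le3KE+\langle G'a^2v,v\rangle\le2\gamma E .
$$
Using (2) again,
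$$
\|av(t)\|^2\le\Lambda E(t)\le\Lambda^2e^{2\gamma t}\|v(0)\|^2 .
$$
The equation gives $\|\dot v\|\le K\|v\|+\frac M2\|av\|$. Since $\gamma-K\ge\Lambda/2$, Gronwall's inequality yields
$$
\|v(t)\|\le\Big(e^{Kt}+\frac{M\Lambda}2\,\frac{e^{\gamma t}-e^{Kt}}{\gamma-K}\Big)\|v(0)\|\le Me^{\gamma t}\|v(0)\| .
$$
In the same way, the propagator from time $s$ to time $t$ has norm at most $Me^{\gamma(t-s)}$.

The transpose of the propagator of the second equation is the backward propagator of $\dot w+D(aw)-bw=0$. The hypotheses are invariant under time reversal, so it obeys the same bound. Duhamel's formula completes the proof. ∎

## 3. Scalar conservation laws

### Proof of Theorem 2

The speed $a=f'(u)$ satisfies
$$
a_t=-a_x\,a . \tag{4}
$$
Thus $|a_t|\le\|a_x\|_\infty|a|$, and Theorem 1 applies. Let $e=v-u$ on the grid, so $e(0)=0$. For the first scheme,
$$
\dot e+D(ae)=-D\big[f(u+e)-f(u)-ae\big]-\big[Df(u)-f(u)_x\big].
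$$
For the second, put $b=f''(u)Du$, which is uniformly bounded by (1). Then
$$
\dot e+aDe+be=-(f'(v)-a)De-\big[f'(v)-a-f''(u)e\big]Du-a(Du-u_x).
$$
While $\|e\|_\infty\le1$, both right sides have norm at most $C(M^{3/2}\|e\|^2+M^{1-s})$. By Theorem 1, the quantity $\epsilon(t)=\sup_{t'\le t}\|e(t')\|$ then satisfies
$$
\epsilon\le C_1\big(M^{2-s}+M^{5/2}\epsilon^2\big).
$$

Assume a priori that $\epsilon\le2C_1M^{2-s}$. For large $M$ this implies $\|e\|_\infty\le1$, and hence
$$
\epsilon\le C_1M^{2-s}\big(1+4C_1^2M^{9/2-s}\big)\le\tfrac32C_1M^{2-s}.
$$
By continuity, the solution exists and the bound holds on all of $[0,T]$. Now use (1). ∎

### Proof of Theorem 3

As in [3] and in Strang [13], we compare with a corrected solution that has a very small defect. Here the correction must also leave the zeros of $f'(u)$ in place.

**Step 1: the corrected solution.** Let $u_0=u(\cdot,0)$ and $a_0=f'(u_0)$. By (4), $a=a_0\chi$ with $\chi=\exp(-\int_0^ta_x\,dt')>0$. Hence
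$$
u=u_0+a_0\phi,\qquad \phi=-\int_0^t\chi u_x\,dt'.
$$
Define
$$
\beta(x,y)=1+y\int_0^1f''(u_0+\sigma a_0y)\,d\sigma,
$$
so that $f'(u_0+a_0y)=a_0\beta(x,y)$.

We claim that $\beta(x,\phi)=\chi$. This is clear where $a_0\ne0$. Where $a_0=0$ we have $u=u_0$, so $\beta(x,\phi)=1-\int_0^t\chi a_x\,dt'=\chi$. Therefore
$$
\phi_t=F(\phi),\qquad F(\phi):=-\beta(x,\phi)\,(u_0+a_0\phi)_x .
$$

Set $\Phi=\phi+\sum_{i=1}^\ell\tau^{2i}\phi_i$, and expand the defect
$$
\frac{\Phi(t+\frac\tau2)-\Phi(t-\frac\tau2)}\tau-F\Big(\frac{\Phi(t+\frac\tau2)+\Phi(t-\frac\tau2)}2\Big)
$$
in powers of $\tau$. Only even powers occur. For $1\le i\le\ell$, the coefficient of $\tau^{2i}$ is $\partial_t\phi_i-F'(\phi)\phi_i-S_i$, where $S_i$ is smooth and depends only on $\phi,\phi_1,\dots,\phi_{i-1}$. Setting these coefficients to zero gives linear transport equations with smooth coefficients. We solve them successively, with zero initial data. The defect is then $O(\tau^{2\ell+2})$.

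Put $U^n=u_0+a_0\Phi(n\tau)$, and let a bar denote the average of levels $n$ and $n+1$. Choose $\ell$ with $(2\ell+2)\theta\ge2m+5$. Multiplying the defect by $a_0$ and using (1), we get
$$
\rho^n:=\frac{U^{n+1}-U^n}\tau+Df(\bar U^n),\qquad\|\rho^n\|\le CM^{-2m-5}.
$$
The coefficients $a^n=f'(\bar U^n)=a_0\,\beta(x,\bar\Phi^n)$ are uniformly bounded and Lipschitz. Also $\beta(x,\bar\Phi^n)=\chi(x,n\tau)+O(\tau)\ge c$. So all the $a^n$ have the sign pattern of $a_0$, and $|a^{n+1}-a^n|\le C\tau|a^n|$.

**Step 2: linear stability.** Suppose that $e^0=0$ and
$$
e^{n+1}-e^n+\tau D(a^n\bar e^n)=\tau g^n. \tag{5}
$$
Take $G$ from Lemma 6, and define the seminorms $|e|_n^2=\langle Ga^ne,e\rangle$. Testing (5) with $2Ga^n\bar e^n$ and using Lemmas 5 and 6 gives
$$
|e^{n+1}|_n^2-|e^n|_n^2\le\tau\Lambda|\bar e^n|_n^2+2\tau\sqrt\Lambda\,\|g^n\|\,|\bar e^n|_n .
$$
Since $2|\bar e^n|_n\le|e^{n+1}|_n+|e^n|_n$, it follows that
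$$
|e^{n+1}|_n-|e^n|_n\le\frac{\tau\Lambda}4\big(|e^{n+1}|_n+|e^n|_n\big)+\tau\sqrt\Lambda\,\|g^n\| .
$$
Also $|e|_{n+1}\le(1+C\tau)|e|_n$. The discrete Gronwall inequality and (2) give $\|a^n\bar e^n\|\le C\max_k\|g^k\|$. Summing (5), we obtain
$$
\max_n\|e^n\|\le CM\max_n\|g^n\| . \tag{6}
$$
In particular, the square linear system (5) is uniquely solvable.

**Step 3: contraction.** The sequence $v^n=U^n+e^n$ solves the scheme exactly when (5) holds with
$$
g^n=-\rho^n-D\big[f(\bar U^n+\bar e^n)-f(\bar U^n)-a^n\bar e^n\big].
$$
Consider the resulting fixed-point map on the ball $\max_n\|e^n\|\le M^{-3}$. By (6), its Lipschitz constant is at most $CM^{5/2}M^{-3}$, and it sends $0$ to a sequence of size $O(M^{-2m-4})$. For large $M$ it therefore has a fixed point of that size. The theorem follows from $\|Ie\|_{H^m}\le CM^m\|e\|$, from $\|U^n-u(n\tau)\|_{H^m}\le C\tau^2$, and from (1). ∎

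## 4. An unstable aliased mode forces divergence

Let $X$ be the Fréchet space of real smooth data for one of the problems (E), (S), (Z). Let $X_N\subset X$ consist of the trigonometric polynomials with frequencies in $\{-N,\dots,N\}^d$. We identify this frequency set with $(\mathbb Z/M)^d$ and write $\operatorname{dist}$ for its cyclic distance.

Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be the $\ell^1$ and $\ell^2$ norms of the Fourier coefficients. The latter is the normalized $L^2$ norm. Operators on the complexification of $X_N$ are block matrices indexed by frequencies, with blocks of size at most $2\times2$.

Interpolation adds up the coefficients whose frequencies agree modulo $M$. Hence we have the aliasing bound
$$
\|I(vw)\|_1\le\|v\|_1\|w\|_1 .
$$
Each scheme therefore has the form
$$
\dot v=N\big(L_Nv+B_N(v,v)\big),\qquad
\|L_Nv\|_1\le C\|v\|_1,\qquad
\|B_N(v,w)\|_1\le C\|v\|_1\|w\|_1, \tag{7}
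$$
where $L_N$ is a Fourier multiplier and $B_N$ is symmetric and bilinear.

Fix a trigonometric polynomial $U\in X$, not necessarily a steady state. Put $A=A_N=L_N+2B_N(U,\cdot)$. Its blocks $A_{kl}$ are uniformly bounded, and vanish when $\operatorname{dist}(k,l)$ exceeds a constant. Consider the following hypothesis.

> **(H)** There are $\nu>0$ and $C$ such that, for all large $N$, we have $\|(\lambda-A_N)^{-1}\|_{2\to2}\le C$ on the line $\operatorname{Re}\lambda=\nu$, and the number of eigenvalues with $\operatorname{Re}\lambda>\nu$, counted with algebraic multiplicity, is between $1$ and $C$.

**Proposition 7.** If (H) holds, then the conclusion of Theorem 4 holds with $\mathcal O=\{u_0\in X:\|u_0-U\|_1<\delta\}$, for some $\delta>0$.

*Proof.* **Step 1: a dichotomy in $\ell^1$.** By a Neumann series, the resolvent is uniformly bounded on a strip $|\operatorname{Re}\lambda-\nu|\le\eta$, for some $\eta>0$. It is also uniformly bounded for $|\lambda|\ge1+\sup_N\|A_N\|_{2\to2}$.

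For these $\lambda$ we use the argument of Combes and Thomas [4]. Conjugating $A$ by the diagonal matrix $e^{c\operatorname{dist}(\cdot,l)}$ changes it by $O(c)$ in norm. For a small fixed $c$ the resolvent bound persists, and so
$$
\big|[(\lambda-A)^{-1}]_{kl}\big|\le Ce^{-c\operatorname{dist}(k,l)} .
$$
In particular, the resolvent is uniformly bounded on $\ell^1$.

Let $\Pi$ be the spectral projection for $\operatorname{Re}\lambda>\nu$. It is real and nonzero. Integrating the resolvent around the two parts of the spectrum gives $|\Pi_{kl}|\le Ce^{-c\operatorname{dist}(k,l)}$ and, for $\sigma\ge0$,
$$
\|e^{-\sigma A}\Pi\|_{1\to1}\le Ce^{-(\nu+\eta)\sigma},\qquad
\|e^{\sigma A}(1-\Pi)\|_{1\to1}\le Ce^{(\nu-\eta)\sigma}.
$$
Define the seminorms
$$
|w|_+=\sup_{\sigma\ge0}e^{(\nu+\eta)\sigma}\|e^{-\sigma A}\Pi w\|_1,\qquad
|w|_-=\sup_{\sigma\ge0}e^{-(\nu-\eta)\sigma}\|e^{\sigma A}(1-\Pi)w\|_1 .
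$$
They satisfy $\|w\|_1\le|w|_++|w|_-\le C\|w\|_1$ and $|w|_+\le C\|\Pi w\|_1$. Moreover,
$$
|e^{\sigma A}w|_+\ge e^{(\nu+\eta)\sigma}|w|_+,\qquad |e^{\sigma A}w|_-\le e^{(\nu-\eta)\sigma}|w|_- .
$$

We use $q(w)=|w|_+-|w|_-$ as a Chetaev function. If $dw/d\sigma=Aw+g$, then almost everywhere
$$
\frac{dq}{d\sigma}\ge\nu q+\eta\|w\|_1-C\|g\|_1 . \tag{8}
$$

**Step 2: comparison of norms on the cone $q\ge0$.** The projection $\Pi$ has bounded rank and bounded $\ell^2$ norm, so $\sum_{k,l}|\Pi_{kl}|^2\le C$. Hence the set $S=\{l:\max_k|\Pi_{kl}|>\varepsilon\}$ has at most $C\varepsilon^{-2}$ elements. Fix $\varepsilon$ so small that, for $l\notin S$,
$$
\sum_k|\Pi_{kl}|\le\sum_{j\in\mathbb Z^d}\min(\varepsilon,Ce^{-c|j|})\le\tfrac12 .
$$
If $y=\Pi y$, then $\|y\|_1\le C\sum_{l\in S}|y_l|+\frac12\|y\|_1$, and so $\|y\|_1\le C\|y\|_2$. Consequently,
$$
q(w)\ge0\quad\Longrightarrow\quad\|w\|_1\le2|w|_+\le C\|\Pi w\|_2\le C\|w\|_2 . \tag{9}
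$$

**Step 3: separation of nearby solutions.** We fix $\delta$ below, independently of $u_0$ and $N$. Let $u_0\in\mathcal O$, and let $u$ be its local smooth solution. Fix an integer $r\ge0$, and put
$$
T_N=\frac{(r+2)\log N}{\nu N}.
$$
By (1), $\pi_Nu$ satisfies (7) up to a residual that is $O(N^{-k})$ in $\ell^1$, for every $k$. Under the a priori bound $\|v_N-\pi_Nu\|_1\le1$, Gronwall's inequality on $[0,T_N]$ loses only the factor $e^{CNT_N}$, which is a fixed power of $N$. So the a priori bound is recovered, and $\|v_N-\pi_Nu\|_1\to0$ uniformly on $[0,T_N]$. Since $\|\pi_Nu-U\|_1\le\|u-U\|_1$, for large $N$ we have
$$
\|v_N(t)-U\|_1\le\delta\qquad(0\le t\le T_N).
$$

Choose a real $y_N\in\operatorname{ran}\Pi$ with $\|y_N\|_1=1$, and put $\tilde u_0=u_0+N^{-r-1}y_N$. Then $\|\tilde u_0-u_0\|_{C^r}=O(1/N)$, and $\tilde u_0\in\mathcal O$ for large $N$. Let $\tilde v_N$ be the corresponding numerical solution. In the time variable $\sigma=Nt$, the difference $w=\tilde v_N-v_N$ satisfies
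$$
\frac{dw}{d\sigma}=Aw+g,\qquad g=2B_N(v_N-U,w)+B_N(w,w).
$$
While $\|w\|_1\le\delta$, we have $\|g\|_1\le C\delta\|w\|_1$. Fix $\delta$ so small that (8) then gives $dq/d\sigma\ge\nu q$.

Initially $q\ge N^{-r-1}$. So, while $t\le T_N$ and $\|w\|_1\le\delta$,
$$
C\|w\|_1\ge q(w)\ge N^{-r-1}e^{\nu Nt}.
$$
The right side equals $N$ at $t=T_N$. Hence, for large $N$, $\|w\|_1$ reaches $\delta$ at a first time $t<T_N$. Both solutions exist up to that time, and (9) gives
$$
\|\tilde v_N(t)-v_N(t)\|_2\ge3\delta_*, \tag{10}
$$
where $\delta_*>0$ is independent of $u_0$, $r$ and $N$.

**Step 4: a fixed datum.** Let $\mathcal G_n$ be the set of $u_0\in\mathcal O$ for which there are $N\ge n$ and $t\in(0,N^{-1/2})$ such that $v_N$ exists on $[0,t]$ and $\|v_N(t)-u_0\|_2>\delta_*$.

This set is open, by continuous dependence for ordinary differential equations. It is dense: by (10), for large $N$ at least one of $u_0$ and $\tilde u_0$ lies in $\mathcal G_n$, and $r$ is arbitrary. By Baire's theorem, $\mathcal G=\bigcap_n\mathcal G_n$ is a dense $G_\delta$ in $\mathcal O$. Since $u(t)\to u_0$ in $L^2$ as $t\to0$, the proposition follows. ∎

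## 5. Proof of Theorem 4

It remains to verify (H) for a suitable $U$ in each case.

### 5.1 The system (Z)

Take $U=e^{-ix}$. The linearized scheme is
$$
\dot w=-\alpha D(e^{ix}\bar w)-(1-\alpha)e^{ix}(D\bar w+i\bar w).
$$
For $w=\sum_{|k|\le N}w_ke^{ikx}$, it reads
$$
\dot w_k=-ik\,\overline{w_{1-k}}\quad(k\ne-N),\qquad
\dot w_{-N}=i\big[(2\alpha-1)N-(1-\alpha)\big]\overline{w_{-N}} .
$$
The last equation arises because $N+1$ is aliased to $-N$.

So, as a real operator, $A_N$ is an orthogonal sum of two parts. On the mode $-N$ it is a symmetric $2\times2$ matrix with eigenvalues $\pm(2\alpha-1)+O(1/N)$. On the other modes, symmetrizing in $k\leftrightarrow1-k$ shows that its symmetric part has norm at most $1/(2N)$. Thus (H) holds with $\nu=|2\alpha-1|/2$.

### 5.2 The Euler equations (E) and the scalar law (S)

The idea is that a large constant drift in the direction $(1,-1)$ suppresses every aliasing interaction except the one between the corners $\pm(N,N)$. That interaction has finite rank and can be computed.

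Let $p$ range over the four vectors $(\pm1,\pm2)$. For (S), take $U=\sum_pe^{ip\cdot x}$. For (E), take
$$
U=(R,-R)+\sum_pW_pe^{ip\cdot x},\qquad W_p=\frac{(p_2,-p_1)}{p_2-p_1},
$$
with $R$ large. Note that $W_{-p}=W_p$, $p\cdot W_p=0$ and $(1,1)\cdot W_p=1$. In this subsection, constants in $O(\cdot)$ are independent of both $R$ and $N$.

**Step 1: the matrix $A_N$.** Its diagonal part $\Delta$ has entries
$$
d_k=-iR(k_1-k_2)/N .
$$
Its other blocks send the frequency $l$ to the frequency $k=l+p-Mn$, where $n\in\{-1,0,1\}^2$ is determined by $k\in\{-N,\dots,N\}^2$.

For (S), such a block is $-ik_1/N$. For (E), let $P_k$ be the orthogonal projection onto $k^\perp$, with $P_0=1$. Up to $O(1/N)$, the block sends $\xi\in l^\perp$ to $-(i/N)P_k\zeta$, where
$$
\zeta=(l\cdot W_p)\xi,\qquad
\zeta=(k\cdot W_p)\xi+(k\cdot\xi)W_p,\qquad
\zeta=(l\cdot W_p)\xi-(W_p\cdot\xi)\,l \tag{11}
$$
for the convective, divergence and rotational forms respectively. We sort these blocks into three classes.

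*(i) Unaliased blocks: $n=0$.* Here $k\cdot W_p=l\cdot W_p$, $k\cdot\xi=p\cdot\xi$ and $P_kl=-P_kp$. Up to $O(1/N)$, the block is $-i(l\cdot W_p/N)P_k$ in all three forms of (E). For (S) it is $-i(k_1+l_1)/(2N)$, up to $O(1/N)$. These leading terms form a skew-Hermitian matrix of norm $O(1)$. Let $H_N$ be the sum of that matrix and $\Delta$. It is skew-Hermitian.

*(ii) Corner blocks: $n=\pm(1,1)$.* For $m\in\mathbb N_0^2$, write $c_\pm(m)=\pm\big((N,N)-m\big)$. These blocks require $p=\pm(1,2)$. They connect exactly the pairs
$$
c_+(0,0)\leftrightarrow c_-(0,1),\qquad c_+(0,1)\leftrightarrow c_-(0,0).
$$
For (E), choose at each $c_\pm(m)$ a real unit vector orthogonal to that frequency, tending to $(1,-1)/\sqrt2$ as $N\to\infty$ with $m$ fixed. We use these as basis vectors.

In a corner block $k+l=O(1)$, so $k\cdot\xi=O(|\xi|)$ and $P_kl=O(1)$. By (11), the entries from $c_+$ to $c_-$ are $-i\kappa+O(1/N)$, and those from $c_-$ to $c_+$ are $i\kappa+O(1/N)$. Here $\kappa=1$ for the convective and rotational forms, and $\kappa=-1$ for the divergence form. The same holds for (S), with $\kappa=-1$.

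So the corner blocks sum to $J\Sigma J^*+O(1/N)$. Here $J$ embeds $\mathbb C^4$ isometrically onto the four modes, and $\Sigma$ is a fixed Hermitian matrix with eigenvalues $1,1,-1,-1$.

*(iii) The remaining blocks: $n_1\ne n_2$.* Call their sum $E$. For these blocks, and $N\ge2$,
$$
|d_k-d_l|\ge R(M-3)/N\ge R .
$$

Altogether,
$$
A_N=A^0+E+O(1/N),\qquad A^0=H_N+J\Sigma J^*,\qquad A^0-\Delta=O(1).
$$

**Step 2: removal of $E$.** Put $Y_{kl}=E_{kl}/(d_k-d_l)$ on the blocks of class (iii), and $Y_{kl}=0$ elsewhere. Each row and column has at most four such blocks, so $Y=O(1/R)$. Also $\Delta Y-Y\Delta=E$. Hence $(1+Y)A_N=A^0(1+Y)+O(1/R+1/N)$. For large $R$ this gives
$$
(1+Y)A_N(1+Y)^{-1}=A^0+O(1/R+1/N). \tag{12}
$$

**Step 3: the limit at the corners.** Fix $R$ and let $N\to\infty$. For fixed $m$, the entries $d_{c_\pm(m)}$ tend to $0$. The entries of $H_N$ in the coordinates $c_\pm(m)$ therefore tend to those of $\mp i\mathcal T$, where $\mathcal T$ is the adjacency operator on $\mathbb N_0^2$ with steps $(\pm1,\pm2)$.

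We have $\mathcal T=\mathcal T_1\otimes\mathcal T_2$. Here $\mathcal T_1$ is the adjacency operator of the half-line $\mathbb N_0$. The operator $\mathcal T_2$ is the direct sum of two copies of $\mathcal T_1$, on the even and on the odd integers. The spectral measure of $\mathcal T_1$ at the endpoint is the semicircle law
$$
d\mu(s)=\frac1{2\pi}\sqrt{4-s^2}\,ds,\qquad|s|\le2 .
$$
So the spectral measure of $\mathcal T$ at $(0,0)$, and also at $(0,1)$, is the image of $\mu\otimes\mu$ under $(s,t)\mapsto st$. This measure is even.

These two sites lie in different invariant subspaces of $\mathcal T$. Also, for large $N$, a fixed power of $H_N$ does not connect opposite corners, since $H_N$ has no aliased blocks. Thus each moment $J^*H_N^jJ$ converges to the scalar matrix $\iint(ist)^j\,d\mu(s)\,d\mu(t)$. It follows that
$$
F_N(\lambda):=J^*(\lambda-H_N)^{-1}J\longrightarrow\varphi(\lambda)\,1_4,\qquad
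\varphi(\lambda)=\iint\frac{\lambda\,d\mu(s)\,d\mu(t)}{\lambda^2+s^2t^2}, \tag{13}
$$
uniformly on each half-plane $\operatorname{Re}\lambda\ge\nu>0$. Indeed, $H_N$ is uniformly bounded for fixed $R$, so the Neumann series gives uniform convergence for large $|\lambda|$. The bound $\|F_N(\lambda)\|\le1/\operatorname{Re}\lambda$ and Vitali's theorem give the rest.

The function $\varphi$ is analytic for $\operatorname{Re}\lambda>0$, tends to $0$ at infinity, and does not depend on $R$. For real $\lambda>0$, integration in $t$ gives
$$
\varphi(\lambda)=\int\frac{2\,d\mu(s)}{\lambda+\sqrt{\lambda^2+4s^2}} .
$$
As $\lambda\downarrow0$, this increases to $\int|s|^{-1}d\mu(s)=\infty$. Hence $\varphi(\lambda_0)=1$ for some $\lambda_0>0$.

**Step 4: verification of (H).** The function $\det(1-\varphi\Sigma)=(1-\varphi^2)^2$ has finitely many zeros in $\operatorname{Re}\lambda\ge\lambda_0/2$. Choose $\nu\in(\lambda_0/2,\lambda_0)$ so that none lies on $\operatorname{Re}\lambda=\nu$. Let $n_0\ge1$ be the number of zeros to the right of this line, with multiplicity.

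We have
$$
\det(\lambda-A^0)=\det(\lambda-H_N)\,\det\big(1-\Sigma F_N(\lambda)\big),
$$
and $H_N$ has purely imaginary spectrum. By (13) and Rouché's theorem, for $N\ge N_0(R)$ the matrix $A^0$ has exactly $n_0$ eigenvalues with $\operatorname{Re}\lambda>\nu$. Moreover,
$$
(\lambda-A^0)^{-1}=(\lambda-H_N)^{-1}+(\lambda-H_N)^{-1}J(1-\Sigma F_N)^{-1}\Sigma J^*(\lambda-H_N)^{-1}.
$$
On the line $\operatorname{Re}\lambda=\nu$ we have $\|(\lambda-H_N)^{-1}\|\le1/\nu$. After increasing $N_0(R)$, (13) therefore gives $\|(\lambda-A^0)^{-1}\|\le C_0$ on that line, with $C_0$ independent of $R$.

Now choose first $R$ and then $N$ so large that the error in (12) has norm at most $1/(2C_0)$. Along the segment from $A^0$ to $(1+Y)A_N(1+Y)^{-1}$, the resolvent on the line stays bounded by $2C_0$. So no eigenvalue crosses the line. Since $(1+Y)^{\pm1}$ are uniformly bounded, (H) holds. Proposition 7 completes the proof of Theorem 4. ∎

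## 6. Scope

For planar data, the three-dimensional Euler schemes reduce to the two-dimensional ones. Theorem 4 therefore also gives globally smooth three-dimensional flows on which all three forms diverge.

Theorems 1–3 hold for both parities of $M$. Theorem 4 is proved along odd grids, and its Euler data have a large mean velocity. We have not treated linear coefficients whose zeros move, split forms for scalar laws, or the skew-symmetric form of the Euler equations. We do not claim that the threshold $s>9/2$ in Theorem 2 is optimal.
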